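# A converse to the Bernstein–von Mises theorem for smooth functionals in semiparametric models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bernstein–von Mises property is shown to be necessary, and not only sufficient, for the frequentist validity of credible intervals for smooth functionals. Suppose that the equal-tailed intervals have at least nominal coverage at all sufficiently high levels, along least favourable alternatives. Then the marginal posterior is asymptotically normal, with efficient centring and variance. In particular, these intervals cannot be conservative. The same conclusion follows from efficiency of the posterior median alone. For linear functionals in Gaussian white noise the prior is arbitrary. In i.i.d. models the posterior must contract at rate $o(n^{-1/4})$ in Hellinger distance, and the form of the prior is again arbitrary. As an application, the semiparametric curse of adaptation is shown to affect every prior.

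## 1. Introduction

A Bayesian interval for a real feature $\psi(\eta)$ of an infinite-dimensional parameter $\eta$ is usually formed from two quantiles of the marginal posterior. Its standard frequentist justification is the Bernstein–von Mises (BvM) property
$$
\Pi\big[\sqrt n\,(\psi(\eta)-\hat\psi_n)/\sigma\in\cdot\mid Y^n\big]\rightsquigarrow \mathcal N(0,1), \tag{1.1}
$$
where $\hat\psi_n$ is an efficient estimator and $\sigma^2$ is the efficiency bound. General sufficient conditions are due to Shen [18], Castillo [5], Rivoirard and Rousseau [14], Bickel and Kleijn [2], and Castillo and Rousseau [6]. Rosa [16] has recently obtained quantitative ones by Stein's method. The main requirement is that the prior be nearly invariant under a small shift in the least favourable direction. This is the *no-bias* condition of [6]. It is hard to check, and it fails for some natural priors [6, 14]; see also the discussions in [13, 21].

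Property (1.1) seems to ask for much more than a user needs. The user needs the interval to cover, and would accept one that is somewhat too long. For functionals that cannot be estimated at rate $\sqrt n$, credible intervals are indeed justified in this way: undersmoothing priors make them conservative (Knapik et al. [9]). Rømer [15] also obtains valid intervals in an inverse problem beyond the reach of the usual BvM theorem. One may therefore hope that, for smooth functionals, some priors fail (1.1) and yet allow for their own bias through a wider or skewed posterior. We show that, in the usual range of the theory, there are no such priors.

The results are as follows.

1. *Necessity.* Coverage at least nominal at all sufficiently high levels, along least favourable alternatives, implies (1.1). So credible intervals are either asymptotically exact and efficient, or they undercover. The no-bias condition of [6] is necessary and sufficient for their validity. For the interval "mean $\pm\,z$ standard deviations" of a $\sqrt n$-consistent posterior, one level suffices.

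2. *Structure.* Every limit of a $\sqrt n$-consistent marginal posterior is a posterior in the Gaussian location model, for a random prior that is independent of the efficient estimator. It follows that (1.1) holds as soon as the posterior median is efficient.

3. *Conditions.* For linear functionals in white noise we assume nothing about the prior. In i.i.d. models we use Hellinger contraction at rate $o(n^{-1/4})$ and the usual expansion of the functional. No entropy bound or uniform likelihood expansion is needed. An example shows that $o(n^{-1/4})$ cannot in general be replaced by $O(n^{-1/4})$.

4. *Adaptation.* Castillo and Rousseau [6, Section 4.3] exhibit an adaptive prior whose posterior is biased for a rough linear functional. We show that, for densities of smoothness greater than $d/2$ on $[0,1]^d$, every rate-optimal prior has this defect, and that the worst-case coverage then tends to zero along a subsequence.

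Some earlier ideas are related to ours. Lindley [11] studied when a posterior is an exact confidence distribution in a one-parameter model. Müller and Norets [12] construct priors whose credible sets have the right coverage at one prescribed level. Item 2 is a posterior analogue of Hájek's convolution theorem [7]. Our analysis of the limit experiment uses Blyth's method [4], which Joshi [8] applied to confidence sets. The argument for the median is close to that of Barnes et al. [1] on linear posterior medians. The coupling in Section 5.6 borrows the idea of sprinkling from percolation theory. Limits of the plug-in principle were shown by Bickel and Ritov [3] and Ritov et al. [13], and Szabó [19] proved undercoverage for linear functionals under an empirical Bayes prior. We know of no earlier result that deduces (1.1) from coverage for a general prior.

Section 2 states the general results. Sections 3 and 4 treat the white noise and density models. Section 5 contains the proofs.

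### Model, prior and notation

Let $(P^n_\eta,\ \eta\in S)$ be a dominated experiment with observation $Y^n$. Let $\Pi$ be a prior on $S$, with posterior $\Pi[\cdot\mid Y^n]$ given by Bayes' formula, and let $\psi:S\to\mathbb R$ be measurable. The true parameter is $\eta_0$, and $P_0^n=P_{\eta_0}^n$. The prior, the functional and $\eta_0$ may all depend on $n$. We write $\phi$ and $\Phi$ for the standard normal density and distribution function.

For a probability measure $\nu$ on $\mathbb R$ and $0<\alpha\le 1/2$, set
$$
C_\alpha(\nu)=\{t:\ \nu(-\infty,t]\ge\alpha,\ \ \nu[t,\infty)\ge\alpha\}.
$$
This is the largest version of the equal-tailed interval of level $1-2\alpha$, and $C_{1/2}(\nu)$ is the set of medians. We write $C_{n,\alpha}$ when $\nu$ is the posterior law of $\psi(\eta)$.

Let $\mathcal M$ be the set of probability measures $\nu$ whose Laplace transform $L_\nu(x)=\int e^{x\theta}\nu(d\theta)$ is finite for all $x$. For $\nu\in\mathcal M$, let $m(\nu)$ be its mean, $v(\nu)$ its variance, and
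$$
T_x\nu(d\theta)=e^{x\theta}\nu(d\theta)/L_\nu(x)
$$
its exponential tilt. Convergence in $\mathcal M$ means weak convergence together with convergence of $L_\nu(j)$ for all $j\in\mathbb Z$.

## 2. Main result

Given scales $\sigma_n>0$, define the local version of the functional by
$$
\tau_n(\eta)=\sqrt n\,(\psi(\eta)-\psi(\eta_0))/\sigma_n .
$$

**Assumption T.** There are statistics $\Delta_n$, measurable sets $A_n\subset S$, and parameters $\eta_{n,h}$, $h\in\mathbb R$, with $\eta_{n,0}=\eta_0$, such that the following hold. Write $P_{n,h}=P^n_{\eta_{n,h}}$.

(T1) For every $h$, we have $\tau_n(\eta_{n,h})\to h$ and, under $P_0^n$,
$$
\Delta_n\rightsquigarrow\mathcal N(0,1),\qquad \log\frac{dP_{n,h}}{dP_0^n}=h\Delta_n-\frac{h^2}2+o_p(1).
$$

(T2) $\Pi[A_n\mid Y^n]\to1$ in $P_0^n$-probability. The law $\nu_n=\nu_n(Y^n)$ of $\tau_n(\eta)$ under $\Pi[\cdot\mid Y^n,A_n]$ belongs to $\mathcal M$ almost surely. (Set $\nu_n=\delta_0$ when it is undefined.)

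(T3) For any finite set of values of $h$ containing $0$, there are observations $Y_h$ on a common probability space, with laws at total variation distance $o(1)$ from $P_{n,h}$, such that
$$
\Delta_n(Y_h)=\Delta_n(Y_0)+h+o_p(1),\qquad \|\nu_n(Y_h)-T_h\nu_n(Y_0)\|_{TV}=o_p(1).
$$

Condition (T3) says that pushing the *data* in the least favourable direction tilts the posterior. In Sections 3 and 4 it is derived from properties of the likelihood, and the prior enters only through the sets $A_n$. The efficient centring is
$$
\hat\psi_n=\psi(\eta_0)+\sigma_n\Delta_n/\sqrt n .
$$
As in [6], we say that the BvM theorem holds if the posterior law of $\tau_n(\eta)-\Delta_n$ converges weakly to $\mathcal N(0,1)$ in $P_0^n$-probability. The posterior is $\sqrt n$-*consistent* if $\Pi[|\tau_n|>M_n\mid Y^n]\to0$ in $P_0^n$-probability whenever $M_n\to\infty$.

**Theorem 2.1.** *Under Assumption T, the following are equivalent.*

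(i) *There is $\alpha_0>0$ such that, for every $\alpha\in(0,\alpha_0)$ and almost every $h$,*
$$
\liminf_n P_{n,h}\big[\psi(\eta_{n,h})\in C_{n,\alpha}\big]\ge1-2\alpha .
$$

(ii) *The posterior is $\sqrt n$-consistent and, for some $z>0$ and almost every $h$,*
$$
\liminf_n P_{n,h}\big[|\psi(\eta_{n,h})-m_n|\le z\,s_n\big]\ge2\Phi(z)-1,
$$
*where $m_n$ and $s_n$ are the mean and standard deviation of $\psi(\eta)$ under $\Pi[\cdot\mid Y^n,A_n]$.*

(iii) *Some posterior median of $\psi(\eta)$ equals $\hat\psi_n+o_p(\sigma_n/\sqrt n)$ under $P_0^n$.*

(iv) *For every $t$, $E^\Pi[e^{t(\tau_n(\eta)-\Delta_n)}\mid Y^n,A_n]\to e^{t^2/2}$ in $P_0^n$-probability.*

(v) *The BvM theorem holds.*

*In that case the coverages in* (i) *and* (ii) *converge to their nominal values, for all $\alpha\in(0,1/2)$, $z>0$ and $h$.*

Condition (i) holds whenever the intervals are asymptotically honest over a set that contains the $\eta_{n,h}$. It may be restricted to levels above $99.9\%$, say, and it places no bound on the length of the intervals. Condition (iii) shows that bias of the posterior median is the only obstruction: the shape and spread of the posterior then take care of themselves. It can be examined in practice by comparing that median with any efficient estimator.

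The proof rests on a description of all possible limits.

**Theorem 2.2.** *Suppose that Assumption T holds and the posterior is $\sqrt n$-consistent. Every subsequence has a further subsequence, and a random element $\mu$ of $\mathcal M$, such that for every $h$, under $P_{n,h}$,*
$$
(\Delta_n,\nu_n)\rightsquigarrow(X,T_X\mu)\quad\text{in }\mathbb R\times\mathcal M,
$$
*where $X\sim\mathcal N(h,1)$ is independent of $\mu$.*

The measure $T_X\mu$ is the posterior in the model $X\sim\mathcal N(\theta,1)$ for the possibly improper prior $e^{\theta^2/2}\mu(d\theta)$. The BvM theorem corresponds to the flat prior, that is, to $\mu=\mathcal N(0,1)$.

The idea behind Theorem 2.1 is now easy to describe. The derivative in $x$ of the mean of $T_x\mu$ is its variance. If the intervals cover, the mean must keep pace with $x$, so the variance averages to one. The posterior thus has no spread to spare, and only the flat prior attains nominal coverage with that much spread.

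**Corollary 1.** *Suppose that Assumption T holds. Suppose also that Assumption A of* [6] *holds in its first-order case, with the same sets $A_n$, the same centring, and $\sigma_n=\|\psi_0^{(1)}\|_L$ constant. In the notation of* [6], *let $\ell_n$ be the log-likelihood and $\eta_t=\eta-t\psi_0^{(1)}/\sqrt n$. Then* (i) *holds if and only if, for every $t$,*
$$
\frac{\int_{A_n}e^{\ell_n(\eta_t)}\,d\Pi(\eta)}{\int_{A_n}e^{\ell_n(\eta)}\,d\Pi(\eta)}=1+o_p(1).
$$

Indeed, Theorem 2.1 of [6] states that $E^\Pi[e^{t\sqrt n(\psi(\eta)-\hat\psi_n)}\mid Y^n,A_n]$ equals this ratio times $e^{t^2\sigma_n^2/2+o_p(1)}$. The displayed condition is therefore (iv).

The alternatives in (i) cannot simply be dropped, since the prior $\delta_{\eta_0}$ always covers at $\eta_0$. As in Le Cam's theorem on superefficiency [10], such points are exceptional.

**Corollary 2.** *Let $(\eta^t)_{0<t<1}$ be a curve in $S$, with scales $\sigma_{n,t}$ and statistics $\Delta_{n,t}$, all measurable in $t$. Suppose that, for every sequence $t_n$ in a compact subset of $(0,1)$, Assumption T holds at $\eta^{t_n}$ with $\sigma_{n,t_n}$, $\Delta_{n,t_n}$ and $\eta_{n,h}=\eta^{t_n+h/\sqrt n}$. Suppose that, for each fixed $t$ and each $\alpha<\alpha_0$,*
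$$
\liminf_nP^n_{\eta^t}\big[\psi(\eta^t)\in C_{n,\alpha}\big]\ge1-2\alpha .
$$
*Let $e_n(t)$ be the expected bounded Lipschitz distance in the BvM theorem at $\eta^t$. Then $e_n\to0$ in Lebesgue measure on $(0,1)$.*

**Remark 1.** We do not know whether a single level suffices for equal-tailed intervals, as it does in (ii). Our proof uses all levels above a threshold.

## 3. Applications to the white noise model

Let $F$ be a measurable map from $S$ to a separable Hilbert space, let $W$ be Gaussian white noise on that space, and observe
$$
Y^n=F(\eta)+n^{-1/2}W .
$$
This covers the direct model $F(f)=f$ on $L^2[0,1]$, as well as linear and nonlinear inverse problems.

**Theorem 3.1.** *Let $g$ be a unit vector. Suppose that $\Pi[A_n\mid Y^n]\to1$ in $P_0^n$-probability and*
$$
\sup_{\eta\in A_n}\big|\tau_n(\eta)-\sqrt n\langle g,F(\eta)-F(\eta_0)\rangle\big|\to0. \tag{3.1}
$$
*Suppose that for every $h$ there are $\eta_{n,h}$ with $\tau_n(\eta_{n,h})\to h$ and $\|\sqrt n(F(\eta_{n,h})-F(\eta_0))-hg\|\to0$. Then Assumption T holds with $\Delta_n=\sqrt n\langle g,Y^n-F(\eta_0)\rangle$.*

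**Example 3.1** (Linear functionals). In the direct model let $\psi(f)=\langle a,f\rangle$, with $a\in L^2$ nonzero. Take $\sigma_n=\|a\|$, $g=a/\|a\|$ and $A_n=L^2$. The expression in (3.1) vanishes. Theorems 2.1 and 2.2 therefore apply to every sequence of priors and every $f_0$. Corollary 2 applies to every line $f_0+tg$.

**Example 3.2** (Squared norm). Let $\psi(f)=\|f\|^2$ and fix $f_0\ne0$. Take $\sigma_n=2\|f_0\|$ and $g=f_0/\|f_0\|$. Then (3.1) holds whenever the posterior contracts in $L^2$ at rate $o(n^{-1/4})$.

For nonlinear functionals this rate cannot be relaxed. Write $f_k$ for the coefficients of $f$ in an orthonormal basis $(e_k)_{k\ge1}$.

**Proposition 1.** *In the direct model let $\psi(f)=f_1+\sum_{k\ge2}(-1)^kf_k^2$ and $f_0=0$. There are priors whose posterior contracts at rate $O(n^{-1/4})$, for which the BvM theorem fails, and for which the coverage of $C_{n,\alpha}$ at $he_1/\sqrt n$ tends to a limit greater than $1-2\alpha$, for all $h$ and $\alpha\in(0,1/2)$.*

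## 4. Application to the density model

### 4.1. Statement

Let $Y^n=(Y_1,\dots,Y_n)$ be i.i.d. with density $p_\eta$ on an arbitrary sample space. The model may be a restricted, semiparametric one. Write $p_0=p_{\eta_0}$ and $d_H^2(p,p')=\int(\sqrt p-\sqrt{p'})^2$.

**Theorem 4.1.** *Let $g=g_n$ be bounded, with $\int gp_0=0$ and $\int g^2p_0=1$. Let $\varepsilon_n\ge n^{-1/2}$, and let $A_n\subset\{\eta:d_H(p_\eta,p_0)\le\varepsilon_n\}$ satisfy $\Pi[A_n\mid Y^n]\to1$ in $P_0^n$-probability. Suppose that*
$$
\|g\|_\infty\sqrt n\,\varepsilon_n^2\to0,\qquad \sup_{\eta\in A_n}\Big|\tau_n(\eta)-\sqrt n\int g\,(p_\eta-p_0)\Big|\to0. \tag{4.1}
$$
*Suppose that for every $h$ there are $\eta_{n,h}$ with $\tau_n(\eta_{n,h})\to h$ and $\sqrt n\,d_H\big(p_{\eta_{n,h}},\,p_0(1+hg/\sqrt n)\big)\to0$. Then Assumption T holds with $\Delta_n=n^{-1/2}\sum_ig(Y_i)$.*

Here $\sigma_ng$ is the efficient influence function, or a truncation of it. The last hypothesis says that the model contains a least favourable submodel. The posterior is not required to charge that submodel, and the prior may be discrete or singular with respect to all its shifts.

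**Example 4.1** (Linear functionals). In the model of all densities let $\psi(f)=\int af$, with $a$ bounded and $\sigma_n^2=\mathrm{Var}_{f_0}(a)$ bounded away from zero. Take $g=(a-\psi(f_0))/\sigma_n$. The only remaining requirement is Hellinger contraction at rate $o(n^{-1/4})$.

**Example 4.2** (Square-root, entropy and power functionals). Let $f_0$ be a fixed non-constant density on $[0,1]$, bounded away from $0$ and $\infty$. For $\int\sqrt f$, the remainder of the first-order expansion is $O(d_H^2(f,f_0))$. The same is true for $\int f\log f$ and $\int f^q$, $q\ge2$, if the densities in $A_n$ are uniformly bounded. In each case (4.1) holds when $\varepsilon_n=o(n^{-1/4})$.

### 4.2. The curse of adaptation holds for every prior

Consider the model of all densities on $[0,1]^d$. For $\beta>0$ and $R>1$, let $\mathcal F$ be the set of densities $f\ge1/2$ with Hölder norm $\|f\|_{\mathcal C^\beta}\le R$.

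**Theorem 4.2.** *Let $\gamma>0$ and $n\varepsilon_n^2=n^\xi$, where*
$$
\frac d{2\beta+d}\le\xi<\min\Big\{\frac12,\ \frac d{2\beta+2\gamma}\Big\}.
$$
*Consider any sequence of priors such that $\sup_{f_0\in\mathcal F}E^n_{f_0}\Pi[d_H(f,f_0)>\varepsilon_n\mid Y^n]\to0$. Then there is a fixed $a\in\mathcal C^\gamma$ such that, for $\psi(f)=\int af$ and every $\alpha\in(0,1/2)$,*
$$
\liminf_n\ \inf_{f_0\in\mathcal F}P^n_{f_0}\big[\psi(f_0)\in C_{n,\alpha}\big]=0 .
$$

When $\beta>d/2$ and $\gamma<d/2$, the theorem applies to every prior that attains the minimax rate $n^{-\beta/(2\beta+d)}$ up to logarithmic factors, whether or not it is adaptive. The sample mean of $a$ gives honest intervals for the same functional.

For $d=1$ and $\beta,\gamma\le1$, a histogram prior with $n^\xi$ bins meets the no-bias condition of [6, Proposition 1] as soon as $\xi>1/(2\beta+2\gamma)$. Thus the exponent above matches the one in that positive result.

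## 5. Proofs

### 5.1. Proof of Theorem 2.2

The space $\mathcal M$ is separable and metrisable, and it has the same Borel sets as for the weak topology. The sets $\{\nu:L_\nu(j)\le c_j\text{ for all }j\in\mathbb Z\}$ are compact. The maps $m$, $v$, $(x,\nu)\mapsto L_\nu(x)$ and $(x,\nu)\mapsto T_x\nu$ are continuous.

By (T1), the sequences $P_{n,h}$ are mutually contiguous. By (T2), under each of them, $\nu_n$ is within $o_p(1)$ in total variation of the unrestricted posterior law of $\tau_n$.

**Lemma 1.** *Under Assumption T, let*
$$
R_n=\inf\{c\ge1:\ \nu_n(-\infty,c]\ge1/c,\ \ \nu_n[-c,\infty)\ge1/c\}.
$$
*If $R_n=O_p(1)$ under $P_{n,h}$ for one $h$, then $(\nu_n)$ is tight in $\mathcal M$ under $P_0^n$. In particular, the posterior is $\sqrt n$-consistent.*

*Proof.* By contiguity, $R_n=O_p(1)$ under every $P_{n,h}$. Fix an integer $j>0$ and $\epsilon>0$, and put $\nu=\nu_n(Y_0)$. By (T3) there is $c$ such that $T_j\nu(-\infty,c]\ge1/(2c)$ with probability at least $1-\epsilon$, for large $n$. On this event,
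$$
1/L_\nu(j)=\int e^{-j\theta}\,T_j\nu(d\theta)\ge e^{-jc}/(2c).
$$
Hence $L_{\nu_n}(j)=O_p(1)$. The case $j<0$ is symmetric. ∎

A $\sqrt n$-consistent posterior satisfies the hypothesis of Lemma 1. So along a subsequence $(\Delta_n,\nu_n)$ converges in law under $P_0^n$ to some $(X,\nu)$. We compute the limit under $P_{n,h}$ in two ways.

By Le Cam's third lemma [20, Theorem 3.10.7], it is the law of $(X,\nu)$ reweighted by $e^{hX-h^2/2}$. By (T3), it is the law of $(X+h,T_h\nu)$. The variable $\mu=T_{-X}\nu$ is unchanged by the latter transformation. Therefore
$$
E\big[G(\mu)e^{hX}\big]=e^{h^2/2}\,E[G(\mu)]
$$
for all $h$ and all bounded measurable $G\ge0$. By uniqueness of Laplace transforms, $X$ is standard normal and independent of $\mu$. Reweighting by $e^{hX-h^2/2}$ gives the statement for every $h$. ∎

### 5.2. An inequality for the quantiles of an exponential family

To use only high levels, we replace the mean and variance by a weighted average of quantiles and its derivative.

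Fix $z_0>0$. The function $H(w)=\int|t|e^{wt-t^2/2}dt$ is even and strictly convex. Integration by parts gives $H''-wH'=2H$. Let
$$
k(w)=c_0H(\min(|w|,z_0)),
$$
with $c_0$ chosen so that $\int k\phi=1$. Then $k$ is even, Lipschitz, and bounded away from $0$ and $\infty$. Define the symmetric measure
$$
\lambda(dw)=k(z_0)\mathbf 1_{|w|>z_0}\,\phi(w)dw+\tfrac12k'(z_0-)\phi(z_0)\,(\delta_{z_0}+\delta_{-z_0})(dw).
$$
On $(-z_0,z_0)$ we have $(k'\phi)'=2k\phi$. Hence, for locally absolutely continuous $u\in L^1(\phi)$,
$$
\int\big(ku+\tfrac12k'u'\big)\phi=\int u\,d\lambda. \tag{5.1}
$$
Taking $u=1$ shows that $\lambda$ is a probability measure.

Let $\mathbb H^1$ be the Gaussian Sobolev space, with squared norm $\int(s^2+s'^2)\phi$. The operator $\partial^*s=ws-s'$ maps each monic Hermite polynomial to the next. It is therefore an isometry from $\mathbb H^1$ onto the centred elements of $L^2(\phi)$.

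For $\nu\in\mathcal M$, let $Q(w)$ be its quantile of order $\Phi(w)$, and let $q=Q-m(\nu)$. The solution of $\partial^*s=q$ in $\mathbb H^1$ is
$$
s(w)=\frac1{\phi(w)}\int_w^\infty q\,\phi .
$$
For $\nu=\mathcal N(y,1)$ we have $s\equiv1$. Set
$$
B(\nu)=\int Qk\phi,\qquad J(\nu)=\int ks'^2\phi,\qquad S(\nu)=\int s\,d\lambda .
$$

Let $\ell(t)=(Q(t)-Q(-t))/2$. Since $s(w)+s(-w)=2\phi(w)^{-1}\int_w^\infty\ell\phi$, Tonelli's theorem gives
$$
S(\nu)=\int_{z_0}^\infty\ell\,\kappa\,\phi,\qquad \kappa(t)=k'(z_0-)+2k(z_0)(t-z_0)>0. \tag{5.2}
$$
The normal case shows that $\int_{z_0}^\infty t\kappa(t)\phi(t)dt=1$.

**Lemma 2.** *For $\nu\in\mathcal M$, the function $x\mapsto B(T_x\nu)$ is continuously differentiable, and*
$$
\frac d{dx}B(T_x\nu)\ge J(T_x\nu)+S(T_x\nu)^2 .
$$

*Proof.* Let $F_x$ be the distribution function of $T_x\nu$, and let $K(p)=\int_0^pk\circ\Phi^{-1}$. Then
$$
B(T_x\nu)=\int\big(\mathbf 1_{\theta>0}-K(F_x(\theta))\big)d\theta .
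$$
We have $-\partial_xF_x(\theta)=\int_{(\theta,\infty)}(t-m(T_x\nu))\,T_x\nu(dt)$. This is continuous in $x$, and is $O(e^{-|\theta|})$ locally uniformly in $x$. So we may differentiate under the integral, and the derivative is continuous. By the group property it suffices to compute it at $x=0$.

There, $-\partial_xF_x(\theta)=N(F_0(\theta))$, where $N(p)=\int_p^1q\circ\Phi^{-1}$. The derivative is thus $\int G(F_0(\theta))d\theta$, with $G=K'N$. The function $G$ is absolutely continuous, vanishes at $0$ and $1$, and has $G'\in L^2[0,1]$. Consequently
$$
G(F_0(\theta))=\int_0^1G'(p)\big(\mathbf 1\{Q(\Phi^{-1}(p))\le\theta\}-\mathbf 1\{m(\nu)\le\theta\}\big)dp .
$$
By Fubini's theorem, the derivative equals $-\int_0^1(q\circ\Phi^{-1})\,G'$.

Now $G\circ\Phi=ks\phi$, whose derivative is $-\phi\,\partial^*(ks)$. The isometry and (5.1) with $u=s^2$ give
$$
\frac d{dx}B(T_x\nu)\Big|_{x=0}=\int\partial^*s\;\partial^*(ks)\,\phi=\int\big(ks^2+ks'^2+k'ss'\big)\phi=J(\nu)+\int s^2d\lambda .
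$$
Jensen's inequality concludes the proof. ∎

Next we measure the coverage that an interval wastes. For $r\in(0,1]$, $y\in\mathbb R$ and $t\ge z_0$, define
$$
d_r(t;\nu,y)=2\Phi(t)-1+2\phi(t)\Big(\frac{\ell(t)}{\sqrt r}-t\Big)-\mathcal N(y,r)\big([Q(-t),Q(t)]\big).
$$
The last probability is at most $2\Phi(\ell(t)/\sqrt r)-1$, and $\Phi$ is concave on $[0,\infty)$. Hence $d_r\ge0$. Put
$$
D_r(\nu,y)=J(\nu)+(S(\nu)-1)^2+\sqrt r\int_{z_0}^\infty\kappa(t)\,d_r(t;\nu,y)\,dt .
$$

**Lemma 3.** *If $r_j\to1$ and $D_{r_j}(\nu_j,y_j)\to0$, then $B(\nu_j)-y_j\to0$. If $D_1(\nu,y)=0$, then $\nu=\mathcal N(y,1)$.*

*Proof.* Since $J(\nu_j)\to0$, the Gaussian Poincaré inequality gives $s_j-\int s_j\phi\to0$ in $\mathbb H^1$. Integration against $\lambda$ is continuous on $\mathbb H^1$ and $S(\nu_j)\to1$, so $s_j\to1$ in $\mathbb H^1$. By the isometry, $q_j(w)\to w$ in $L^2(\phi)$. By monotonicity this convergence is also pointwise.

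Suppose that $m(\nu_j)-y_j\to e\in[-\infty,\infty]$ along a subsequence. Then $d_{r_j}(t;\nu_j,y_j)$ tends to $2\Phi(t)-1-\Phi(e+t)+\Phi(e-t)$, which is positive unless $e=0$. Fatou's lemma forces $e=0$. Since $k$ is even, $B(\nu_j)-y_j\to0$. Applying the same argument to a constant sequence proves the second assertion. ∎

### 5.3. The limit experiment

**Proposition 2.** *Let $\mu$ be a random element of $\mathcal M$, and write $\mu_x=T_x\mu$. Under $P_h$, let $X\sim\mathcal N(h,1)$ be independent of $\mu$. Each of the following implies that $\mu=\mathcal N(0,1)$ almost surely.*

(a) *$P_h[h\in C_\alpha(\mu_X)]\ge1-2\alpha$ for every $\alpha\in(0,\alpha_0)$ and almost every $h$.*

(b) *$P_h[|h-m(\mu_X)|\le z\sqrt{v(\mu_X)}]\ge2\Phi(z)-1$ for some $z>0$ and almost every $h$.*

(c) *$X\in C_{1/2}(\mu_X)$, $P_0$-almost surely.*

For (a) and (b) we average over $h$. Let $\delta\in(0,1)$ and $r=1-\delta^2$. Draw $h\sim\mathcal N(0,r/\delta^2)$ and then $X\sim\mathcal N(h,1)$, independently of $\mu$. Write $E$ and $\|\cdot\|_2$ for the expectation and $L^2$-norm under this joint law. Then $X\sim\mathcal N(0,\delta^{-2})$, and $h$ given $(X,\mu)$ is $\mathcal N(rX,r)$. We use Stein's identity
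$$
E\,u'(X)=\delta^2E[Xu(X)]. \tag{5.3}
$$
It holds for continuously differentiable $u$, possibly depending on $\mu$, such that $u'$ is bounded below by a constant and $E|Xu(X)|<\infty$.

*Proof under* (a). The coverage is upper semicontinuous in $h$, so the inequality in (a) holds for every $h$. Choose $z_0$ with $\Phi(-z_0)<\alpha_0$, and set $b(x)=B(\mu_x)-x$.

*Step 1: a moment bound.* Let $\alpha<\alpha_0$. The measures $\mu_y$ increase stochastically with $y$. So if $\mu_x(-\infty,x]<\alpha$, then $x\notin C_\alpha(\mu_y)$ for all $y\ge x$. Taking $h=x$ in (a) gives
$$
P\big[\mu_x(-\infty,x]<\alpha\big]\le4\alpha .
$$
Moreover,
$$
\int e^{\theta-x}d\mu_x=\Big(\int e^{x-\theta}d\mu_{x+1}\Big)^{-1}\le\frac e{\mu_{x+1}(-\infty,x+1]} .
$$
Together with the symmetric bounds, this shows that $Z_x=\int e^{|\theta-x|}d\mu_x$ satisfies $P[Z_x>u]\le C/u$, uniformly in $x$. Jensen's inequality gives $|b(x)|\le\|k\|_\infty\log Z_x$. Therefore
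$$
\sup_xE\,b(x)^4<\infty. \tag{5.4}
$$

*Step 2: the averaged inequality.* Below, $J$, $S$ and $\ell$ are evaluated at $\mu_X$. By Lemma 2, (5.3) and (5.4),
$$
E[J+S^2]\le1+\delta^2E[Xb(X)]\le1+\delta\|b(X)\|_2<\infty. \tag{5.5}
$$
For any $\nu$, we have $C_{\Phi(-t)}(\nu)=[Q(-t),Q(t)]$ for all but countably many $t$. Averaging (a) over $h$ therefore gives, for almost every $t\ge z_0$,
$$
E\,d_r(t;\mu_X,rX)\le2\phi(t)\big(E\,\ell(t)/\sqrt r-t\big).
$$
Multiply by $\sqrt r\,\kappa(t)$ and integrate. By (5.2),
$$
\sqrt r\,E\int_{z_0}^\infty\kappa(t)\,d_r(t;\mu_X,rX)\,dt\le2E S-2\sqrt r .
$$
Adding $E[J+(S-1)^2]$ and using (5.5), we obtain
$$
E\,D_r(\mu_X,rX)\le2(1-\sqrt r)+\delta\|b(X)\|_2\le2\delta^2+\delta\|b(X)\|_2. \tag{5.6}
$$

*Step 3: conclusion.* Let $\delta\to0$. By (5.4), the right side of (5.6) tends to zero. Lemma 3 gives $B(\mu_X)-rX\to0$ in probability. Since $X-rX=\delta^2X\to0$ in probability, so does $b(X)$. By (5.4), $\|b(X)\|_2\to0$.

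The right side of (5.6) is thus $o(\delta)$. As $X$ has density $\delta\phi(\delta x)$, this means that
$$
E\int D_r(\mu_x,rx)\,\phi(\delta x)\,dx\to0 .
$$
By Fatou's lemma, $E\int D_1(\mu_x,x)\,dx=0$. By Lemma 3, almost surely $\mu_x=\mathcal N(x,1)$ for some $x$. Tilting back gives $\mu=\mathcal N(0,1)$. ∎

*Proof under* (b). For $u\in\mathbb R$ and $v\ge0$, set
$$
G(u,v)=\Phi(u+z\sqrt v)-\Phi(u-z\sqrt v)-(2\Phi(z)-1).
$$
For a large constant $U$, let
$$
\omega(u)=z\phi(z)\min(1,U^2/u^2),\qquad D^*(u,v)=\omega(u)(v-1)-G(u,v).
$$
We claim that $D^*\ge0$, and that $D^*$ is bounded away from zero outside each neighbourhood of $(0,1)$. There are three cases.

- If $|u|\le U$, then $D^*=[z\phi(z)(v-1)-G(0,v)]+[G(0,v)-G(u,v)]$. The function $G(0,\cdot)$ is strictly concave, with value $0$ and slope $z\phi(z)$ at $v=1$. So the first bracket is positive for $v\ne1$, and it tends to infinity with $v$. The second is nonnegative, and is positive when $u\neq0$ and $v>0$.
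- If $|u|>U$ and $z\sqrt v\le|u|/2$, then $D^*\ge2\Phi(z)-1-z\phi(z)-\Phi(-U/2)$. This is positive for large $U$, since $2\Phi(z)-1>2z\phi(z)$.
- If $|u|>U$ and $z\sqrt v>|u|/2$, then $D^*\ge z\phi(z)(U^2/(4z^2)-1)-1\ge1$ for large $U$.

Now put $u(x)=(m(\mu_x)-rx)/\sqrt r$ and $v(x)=v(\mu_x)/r$, so that $u'=\sqrt r\,(v-1)$. Averaging (b) over $h$ gives $E\,G(u(X),v(X))\ge0$. The function $\Omega(u)=\int_0^u\omega$ is bounded. By (5.3),
$$
E\,D^*(u(X),v(X))\le r^{-1/2}E\,(\Omega\circ u)'(X)\le r^{-1/2}\,\delta\,\|\Omega(u(X))\|_2 .
$$
As $\delta\to0$, the right side tends to zero. Hence $u(X)\to0$ in probability, and the right side is in fact $o(\delta)$. Fatou's lemma, as in Step 3, shows that almost surely $m(\mu_x)=x$ for almost every $x$. Since $m(\mu_x)=(\log L_\mu)'(x)$, we get $L_\mu(x)=e^{x^2/2}$. ∎

*Proof under* (c). Fix a realisation of $\mu$ for which $x$ is a median of $\mu_x$ for almost every $x$. Let $\rho(d\theta)=e^{\theta^2/2}\mu(d\theta)$. Discarding the countably many atoms, we have
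$$
\int\operatorname{sign}(\theta-x)\,\phi(\theta-x)\,\rho(d\theta)=0\quad\text{for almost every }x .
$$
The left side is the derivative of the locally absolutely continuous function $K*\rho$, where $K(t)=\Phi(-|t|)$. So $K*\rho$ is constant. In particular, $\sup_x\rho[x,x+1]<\infty$, and $K*(\rho-c\,\mathrm{Leb})=0$ for some $c$.

The Fourier transform of $K$ is positive at $0$. At $y\ne0$ it equals $(2/y)\int_0^\infty\phi(t)\sin(yt)\,dt$, which is positive because $\phi$ is strictly decreasing on $[0,\infty)$. Wiener's theorem [17, Chapter 9] states that a bounded function annihilated by an integrable kernel with nowhere vanishing Fourier transform is zero almost everywhere. Apply it to $\chi*(\rho-c\,\mathrm{Leb})$, for $\chi$ continuous with compact support. We get $\rho=c\,\mathrm{Leb}$, that is, $\mu=\mathcal N(0,1)$. ∎

### 5.4. Proof of Theorem 2.1 and Corollary 2

Each of (i)–(v) implies the hypothesis of Lemma 1. For (i), fix an $h$ at which the inequality holds along a sequence $\alpha\downarrow0$. With $P_{n,h}$-probability at least $1-2\alpha-o(1)$, the posterior of $\tau_n$ puts mass at least $\alpha$ on each side of $h+o(1)$. So $R_n=O_p(1)$ under $P_{n,h}$. The other cases are immediate, by Markov's inequality in the case of (iv).

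Theorem 2.2 therefore applies under each condition. It suffices to show that each of them is equivalent to the following statement:

(∗) the posterior is $\sqrt n$-consistent, and every subsequential limit $\mu$ equals $\mathcal N(0,1)$ almost surely.

Suppose that (∗) holds. Then, under every $P_{n,h}$, the measure $\nu_n$ translated by $-\Delta_n$ converges in probability to $\mathcal N(0,1)$ in $\mathcal M$, and $\Delta_n\rightsquigarrow\mathcal N(h,1)$. Its quantiles, moments and Laplace transform converge too. This gives (i)–(v) and the last assertion of the theorem.

Conversely, either of (iv) and (v) gives $T_X\mu=\mathcal N(X,1)$ almost surely, and hence (∗). For the other conditions, note that $\{(\nu,t):t\in C_\alpha(\nu)\}$ is closed for the weak topology, and that $\{(\nu,t):|t-m(\nu)|\le z\sqrt{v(\nu)}\}$ is closed in $\mathcal M\times\mathbb R$. By the portmanteau theorem, (i), (ii) and (iii) imply (a), (b) and (c) of Proposition 2, respectively. This gives (∗). ∎

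For Corollary 2, enumerate the rationals $\alpha_j$ in $(0,\alpha_0)$, and set
$$
c_n(t)=\sum_j2^{-j}\Big(1-2\alpha_j-P^n_{\eta^t}\big[\psi(\eta^t)\in C_{n,\alpha_j}\big]\Big)_+
$$
on $(0,1)$, with $c_n=0$ elsewhere. By dominated convergence, $\int c_n\to0$. Let $\bar c_n(t)=\int c_n(t+h/\sqrt n)\phi(h)\,dh$. Then also $\int\bar c_n\to0$.

If the conclusion fails, there are $\epsilon>0$, a compact interval in $(0,1)$, and a subsequence along which $e_n>\epsilon$ on a subset of that interval of measure at least $\epsilon$. Choose $t_n$ in this subset with $\bar c_n(t_n)\to0$. Along a further subsequence, $c_n(t_n+h/\sqrt n)\to0$ for almost every $h$. So (i) holds at $\eta^{t_n}$ for rational $\alpha$, and for all $\alpha<\alpha_0$ by monotonicity. Theorem 2.1 gives $e_n(t_n)\to0$, a contradiction. ∎

### 5.5. Proof of Theorem 3.1 and Proposition 1

Condition (T1) follows from the Cameron–Martin formula. Take $Y_0\sim P_0^n$ and $Y_h=Y_0+hg/\sqrt n$. The law of $Y_h$ is within $o(1)$ of $P_{n,h}$ in total variation, and $\Delta_n(Y_h)=\Delta_n(Y_0)+h$.

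The likelihood $\exp(n\langle F(\eta),Y\rangle-n\|F(\eta)\|^2/2)$ at $Y_h$ equals its value at $Y_0$ multiplied by $\exp(h\sqrt n\langle g,F(\eta)\rangle)$. By (3.1), this factor equals $e^{h\tau_n(\eta)+o(1)}$ uniformly on $A_n$, up to a constant free of $\eta$. The marginal likelihood at $Y_h$ is almost surely finite for all integer $h$. These two facts give (T2) and (T3). ∎

For Proposition 1, let $f_1$ and $Z$ be independent standard normal variables under the prior. If $Z>0$, select the first $n^2$ even indices. Otherwise select the first $n^2$ odd indices greater than $1$. On the selected indices put $f_k=\pm|Z|^{1/2}n^{-5/4}$, with independent fair signs, and set all other coefficients with $k\ge2$ to zero. Then
$$
\psi(f)=f_1+Z/\sqrt n,\qquad \|f\|^2=f_1^2+|Z|/\sqrt n .
$$
Under $he_1/\sqrt n$, the observations $(Y_k)_{k\ge2}$ are pure noise. Given $Z$, their marginal likelihood ratio has mean one and second moment
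$$
\cosh(|Z|n^{-3/2})^{n^2}\le e^{Z^2/(2n)}\to1 .
$$
By dominated convergence, the posterior of $Z$ tends to $\mathcal N(0,1)$ in total variation, in probability. It is independent of the posterior of $f_1$. Hence the posterior contracts at rate $O(n^{-1/4})$, and the posterior of $\sqrt n(\psi(f)-Y_1)$ tends to $\mathcal N(0,2)$. The coverage tends to $2\Phi(\sqrt2\,\Phi^{-1}(1-\alpha))-1>1-2\alpha$. ∎

### 5.6. Proof of Theorem 4.1

By (4.1), $\|g\|_\infty=o(\sqrt n)$. Lindeberg's theorem and a Taylor expansion give (T1) for the product laws with marginal $p_0(1+hg/\sqrt n)$. These are within $o(1)$ of $P_{n,h}$ in total variation, so (T1) holds.

Let $\tilde\tau(\eta)=\sqrt n\int g(p_\eta-p_0)$. We have
$$
p_\eta-p_0=2\sqrt{p_0}\,(\sqrt{p_\eta}-\sqrt{p_0})+(\sqrt{p_\eta}-\sqrt{p_0})^2 .
$$
Hence $|\tilde\tau|\le3\sqrt n\,\varepsilon_n$ on $A_n$ for large $n$. In particular $\tau_n$ is bounded on $A_n$, which gives (T2).

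*The coupling.* Choose $M=M_n$ such that $M/\|g\|_\infty\to\infty$ and $M\sqrt n\,\varepsilon_n^2\to0$. Then $M\to\infty$ and $M/\sqrt n\to0$. Mark each index $i\le n$ independently with probability $M/\sqrt n$. At an unmarked index, draw one observation from $p_0$ and use it for every $h$. At a marked index, draw $Y_{h,i}$ independently from $p_0(1+hg/M)$; for large $n$ this is a density between $p_0/2$ and $2p_0$.

The sample $Y_h$ is then exactly i.i.d. from $p_0(1+hg/\sqrt n)$. The number $N$ of marked indices satisfies
$$
N/(M\sqrt n)=1+O_p\big((M\sqrt n)^{-1/2}\big). \tag{5.7}
$$
Let $\mathcal G$ be generated by the marks and the unmarked observations. Given $\mathcal G$, the difference $\Delta_n(Y_h)-\Delta_n(Y_0)$ has mean $hN/(M\sqrt n)$ and variance at most $3N/n$. This proves the first half of (T3).

*The marked likelihood.* Put $\Lambda_h(\eta)=\prod_{i\text{ marked}}(p_\eta/p_0)(Y_{h,i})$. For $\eta\in A_n$,
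$$
E[\Lambda_h(\eta)\mid\mathcal G]\le\Big(1+\frac{h\tilde\tau(\eta)}{M\sqrt n}\Big)^N .
$$
Using $\sqrt{p_\eta p_0}=\frac12(p_\eta+p_0)-\frac12(\sqrt{p_\eta}-\sqrt{p_0})^2$, we also have
$$
E\big[\sqrt{\Lambda_h(\eta)}\mid\mathcal G\big]\ge\Big(1+\frac{h\tilde\tau(\eta)}{2M\sqrt n}-\varepsilon_n^2\Big)^N .
$$
Take logarithms. We have $N\varepsilon_n^2=o_p(1)$, which also controls the quadratic terms of the expansion. By (5.7), uniformly on $A_n$,
$$
\tilde\tau(\eta)\Big(\frac N{M\sqrt n}-1\Big)=O_p\big((\sqrt n\,\varepsilon_n^2/M)^{1/2}\big)=o_p(1).
$$
Let $V_h=\Lambda_he^{-h\tau_n}$. By (4.1), it follows that $E[V_h\mid\mathcal G]\le1+o_p(1)$ and $E[\sqrt{V_h}\mid\mathcal G]\ge1-o_p(1)$, uniformly on $A_n$. So $E[(\sqrt{V_h}-1)^2\mid\mathcal G]=o_p(1)$ uniformly. The Cauchy–Schwarz inequality gives
$$
\sup_{\eta\in A_n}E\big[|V_h(\eta)-1|\mid\mathcal G\big]=o_p(1). \tag{5.8}
$$

*The posteriors.* Let $\tilde\Pi$ be the prior restricted to $A_n$ and updated with the unmarked observations. It is well defined with probability tending to one, since $\Pi[A_n\mid Y_0]\to1$. Let $\tilde\Pi_h$ be the probability measure proportional to $e^{h\tau_n}\tilde\Pi$. It is $\mathcal G$-measurable, so (5.8) and Fubini's theorem give
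$$
\int\big(|V_h-1|+|V_0-1|\big)\,d\tilde\Pi_h=o_p(1).
$$
The measure $\Pi[\cdot\mid Y_h,A_n]$ is proportional to $V_h\tilde\Pi_h$. The measure $e^{h\tau_n}\Pi[\cdot\mid Y_0,A_n]$ is proportional to $V_0\tilde\Pi_h$. After normalisation, both are within $o_p(1)$ of $\tilde\Pi_h$ in total variation. Taking images under $\tau_n$ proves the second half of (T3). ∎

### 5.7. Proof of Theorem 4.2

We first show that a posterior cannot cover the truth by being very diffuse.

**Lemma 4.** *Under Assumption T, for every $\alpha>0$ and $M_n\to\infty$,*
$$
P_0^n\Big[\psi(\eta_0)\in C_{n,\alpha},\ \ \Pi[|\tau_n|>M_n\mid Y^n]\ge1/2\Big]\to0 .
$$

*Proof.* By (T2) and symmetry, it suffices to show that $P_0^n(E_n)\to0$ for each $c>0$, where
$$
E_n=\{\nu_n(-\infty,0]\ge c,\ \ \nu_n(M_n,\infty)\ge c\}.
$$
Fix $0\le h_1<\dots<h_p\le\delta$, and use the coupling (T3). With $\nu=\nu_n(Y_0)$, set
$$
\varrho(h)=T_h\nu(M_n,\infty)\big/T_h\nu(-\infty,0].
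$$
Outside an event of probability $o(1)$, $Y_{h_j}\in E_n$ implies $\varrho(h_j)\in[c/2,2/c]$. But $\varrho(h')\ge e^{(h'-h)M_n}\varrho(h)$ for $h'>h$. So for large $n$ at most one $\varrho(h_j)$ lies in this range, and $\sum_jP_{n,h_j}(E_n)\le1+o(1)$.

By (T1), $P_{n,h_j}(E_n)\ge P_0^n(E_n)-\delta-o(1)$. Hence $\limsup_nP_0^n(E_n)\le1/p+\delta$, where $p$ and $\delta$ are arbitrary. ∎

*A random functional.* Let $u$ be smooth with compact support in $(0,1)^d$, with $\int u=0$ and $\|u\|_\infty=1$. Put $c_u=\int u^2$. For $l\ge1$, the $2^{ld}$ functions $u_{l,j}=u(2^l\cdot-j)$, $j\in\{0,\dots,2^l-1\}^d$, have disjoint supports. Take independent fair signs $s_{l,j}$, and independent variables $\zeta_l$ uniform on $[0,1]$. Set
$$
U_l=\sum_js_{l,j}u_{l,j},\qquad a=\sum_{l\ge1}l^{-2}2^{-l\gamma}\zeta_lU_l .
$$
Since $\|U_l\|_{\mathcal C^\gamma}\lesssim2^{l\gamma}$, we always have $a\in\mathcal C^\gamma$.

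Choose $\xi<\xi'<d/(2\beta+2\gamma)$, and $l=l_n$ such that $K=2^{ld}\asymp n^{\xi'}$. Let $b=c2^{-l\beta}$, with $c$ small enough that $f_n=1+bU_l\in\mathcal F$. The conditions on $\xi$ and $\xi'$ give
$$
b=o(\varepsilon_n),\qquad \varepsilon_n^2=o(b),\qquad n\varepsilon_n^2=o(K),\qquad \frac{\sqrt n\,b\,l^{-2}2^{-l\gamma}}{\log n}\to\infty. \tag{5.9}
$$

*The posterior misses the perturbation.* Draw the signs and the $\zeta$'s, then $Y^n$ from $f_n$, and then $f$ from the posterior. With probability tending to one, $\|\sqrt f-1\|_2\le2\varepsilon_n$. On this event,
$$
\int U_l(f-1)=2\sum_js_{l,j}w_j+O(\varepsilon_n^2),\qquad w_j=\int u_{l,j}(\sqrt f-1),\qquad \sum_jw_j^2\le\frac{4c_u\varepsilon_n^2}K .
$$
The likelihood factorises over $j$. So, given $(Y^n,f)$, the signs $s_{l,j}$ are independent, with means $m_j=E[s_{l,j}\mid Y^n]$.

Let $p_\pm$ be the marginal density of $Y^n$ given $s_{l,j}=\pm1$. The squared Hellinger distance is jointly convex and is subadditive over products, so
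$$
E\,m_j^2=\frac12\int\frac{(p_+-p_-)^2}{p_++p_-}\le d_H^2(p_+,p_-)\lesssim\frac{nb^2}K .
$$
The conditional second moment of $\sum_js_{l,j}w_j$ is at most $(1+\sum_jm_j^2)\sum_jw_j^2$. By (5.9), this sum is $O_p((1+\sqrt n\,b)\varepsilon_n/\sqrt K)=o_p(b)$. Since $\int U_l(f_n-1)=c_ub$, we conclude that
$$
\int U_l(f-f_n)=-(c_u+o_p(1))\,b .
$$

*Conclusion.* The difference $\psi(f)-\psi(f_n)$ is affine in $\zeta_l$, with slope $l^{-2}2^{-l\gamma}\int U_l(f-f_n)$. The uniform variable $\zeta_l$ is independent of the slope and of the intercept. By (5.9),
$$
P\big[\sqrt n\,|\psi(f)-\psi(f_n)|\le\log n\big]\to0 .
$$
So there are a subsequence and a realisation of the signs and the $\zeta$'s for which the posterior probability of this event tends to zero in $P^n_{f_n}$-probability.

Fix this realisation. The function $a$ is necessarily non-constant, so $\sigma_n^2=\mathrm{Var}_{f_n}(a)$ is bounded away from $0$ and $\infty$. Since $\xi<1/2$, Example 4.1 shows that Assumption T holds at $f_n$. Lemma 4 with $M_n=(\log n)/\sigma_n$ then gives $P^n_{f_n}[\psi(f_n)\in C_{n,\alpha}]\to0$ along the subsequence, for every $\alpha$. ∎
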